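# Almost all Steiner triple systems are resolvable, and the chromatic index of random hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a regular uniform hypergraph with small codegrees decomposes into perfect matchings as soon as it robustly contains the absorbers normally used to find a single perfect matching. We deduce the conjecture of Ferber and Kwan that almost all Steiner triple systems of order $n\equiv3\pmod 6$ are resolvable. We also determine the chromatic index of the random $k$-uniform hypergraph exactly, for every $k\ge3$ and every edge probability. Finally, we show that regular $k$-uniform hypergraphs of density at least $1/2+o(1)$ and order divisible by $k$ have 1-factorizations.

## 1. Introduction

We identify a $k$-uniform hypergraph, or *$k$-graph*, with its edge set. Its chromatic index $\chi'(H)$ is the least number of matchings partitioning it. A *1-factorization* is a partition into perfect matchings. Every $k$-graph on $n$ vertices satisfies

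$$\chi'(H)\ \ge\ \max\Big\{\Delta(H),\ \Big\lceil \frac{|H|}{\lfloor n/k\rfloor}\Big\rceil\Big\}.\tag{1}$$

Baranyai [1] proved equality for complete $k$-graphs. When codegrees are small, the nibble method shows that (1) is asymptotically tight [12, 16, 19], but it leaves an error polynomial in $\Delta(H)$. We prove equality in three settings. Throughout, $k$ is fixed and "whp" means with probability tending to 1 as $n\to\infty$.

**Steiner triple systems.** A Steiner triple system is *resolvable* if it has a 1-factorization. Some systems of order $n\equiv3\pmod6$ have no perfect matching [3]. Kwan [15] proved that almost all have one. Ferber and Kwan [8] proved that almost all have $(1/2-o(1))n$ disjoint perfect matchings, and conjectured that almost all are resolvable. Bowtell and Montgomery [2] proved the analogue for Latin squares and noted that the conjecture seems to need new ideas.

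**Theorem 1.** *Let $H$ be a uniformly random Steiner triple system on $[n]$. If $n\equiv3\pmod6$, then whp $H$ is resolvable. If $n\equiv1\pmod6$, then whp $H$ decomposes into $(n-1)/2$ matchings that each miss one vertex and one matching of size $(n-1)/6$.*

**Random hypergraphs.** Chatterjee, Ferber, Sales and Shurman [4] proved that the binomial random hypergraph $H^{(3)}_{n,p}$ whp has $\chi'=\Delta$ when $n^{-2/3-1/200}\le p\le0.99$, and announced an extension to $p\ge\operatorname{polylog}(n)/n$. They showed that $\chi'>\Delta$ whp when $k\ge4$, $k\nmid n$ and $p\ge Cn^{3-k}\log n$. They asked for which $p$ one has $\chi'=\Delta$ when $k\ge4$ and $k\mid n$. We settle all cases.

**Theorem 2.** *For every $k\ge3$ and every $p=p(n)\in[0,1]$, whp $H=H^{(k)}_{n,p}$ satisfies (1) with equality. In particular, if $k\mid n$ then whp $\chi'(H)=\Delta(H)$.*

**Dense regular hypergraphs.** Cheng, Glock and Lane [5], proving a conjecture of Glock, Kühn and Osthus, showed that a regular $k$-graph with $k\mid n$ has a 1-factorization if every $(k-1)$-set lies in at least $(1/2+o(1))n$ edges. We need only the corresponding condition on vertex degrees. The examples in [5] show that $1/2$ is optimal.

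**Theorem 3.** *Let $k\ge3$ and $\varepsilon>0$, and let $n$ be a sufficiently large multiple of $k$. Every $d$-regular $k$-graph on $n$ vertices with $d\ge(\frac12+\varepsilon)\binom{n-1}{k-1}$ has a 1-factorization.*

### The general theorem

Let $\Delta_2(H)$ be the largest number of edges containing a given pair. For a $k$-set $S$, an *$S$-absorber* is a pair of edge-disjoint matchings $M^+,M^-$ with $V(M^+)=V(M^-)\sqcup S$. Its *interior* is $V(M^-)$. An $n$-vertex $k$-graph $H$ with maximum degree $\Delta$ is *$\gamma$-absorbing* if:

- **(A1)** $\Delta_2(H)\le\Delta/(\gamma n)$.
- **(A2)** For every $k$-set $S$, every set $X$ of at most $\gamma n$ vertices, and every $F\subseteq H$ with $\Delta(F)\le\gamma\Delta$, there is an $S$-absorber in $H\setminus F$ whose interior avoids $X$ and has at most $1/\gamma$ vertices.

**Theorem 4.** *For all $k\ge2$ and $\gamma>0$ there is $\eta>0$ such that the following holds for large $n$. Let $H$ be a $\gamma$-absorbing $k$-graph on an $n$-set $V$. Let $U_1,\dots,U_q\subseteq V$ have sizes divisible by $k$ and at least $(1-\eta)n$. Suppose every vertex $v$ lies in exactly $d_H(v)\ge(1-\eta)q$ of these sets. Then $H$ decomposes into matchings $M_1,\dots,M_q$ with $V(M_c)=U_c$.*

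Call a pair $(v,c)$ with $v\in U_c$ a *cell*, lying in *row* $v$ and *column* $c$. An edge $e$ of colour $c$ *covers* $(v,c)$ for each $v\in e$. We must colour the edges so that they cover exactly the cells, each once.

An $S$-absorber whose two matchings receive colours $a$ and $b$ behaves like an edge $S$ that may take either colour. From such pieces we simulate edges that may take any of three colours, and from these we build a switching circuit that corrects the errors left by the nibble. The circuit is simple because a recolouring preserves column totals only modulo $k$, so only residues have to be transported.

Designing an abstract template first follows [17, 2], and simulated edges appear in [6, 5]. Our fractional step is a form of the regularity boosting of [11].

We use Chernoff bounds, with union bounds over polynomially many events, without comment. We also use two nibble results.

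**Ehard–Glock–Joos [7, Theorem 1.2].** *For $r\ge2$ and $\delta\in(0,1)$ there is $\epsilon>0$ such that the following holds for large $D$. Let $\mathcal H$ be an $r$-graph with $\Delta(\mathcal H)\le D$, $\Delta_2(\mathcal H)\le D^{1-\delta}$ and $|\mathcal H|\le\exp(D^{\epsilon^2})$. Given at most $\exp(D^{\epsilon^2})$ sets $P\subseteq\mathcal H$ with $|P|\ge D^{1+\delta}$, some matching contains $(1\pm D^{-\epsilon})|P|/D$ members of each.*

**Molloy–Reed [16].** *A $k$-graph with $\Delta\le D$ and $\Delta_2\le C=o(D)$ has list chromatic index at most $D+O\big(D(D/C)^{-1/k}\log^4(D/C)\big)$.*

## 2. The template

A *template* is a $k$-uniform multihypergraph in which every vertex has a *palette* of colours and every edge has a *list* of three colours.

**Lemma 5.** *Let $q$ be large, $m\ge4$, $r=\lceil\log_2m\rceil$, $0\le z\le m$ and $k\mid z$. Suppose each $v\in V$ is given $m(r+1)$ distinct colours $c_v(j,i)\in[q]$, for $j\in[m]$ and $0\le i\le r$, and no colour is given to more than $\nu$ vertices. Call the pairs $(v,c_v(j,0))$ **inputs**. Call a set of inputs **admissible** if it has exactly $z$ members in each row and a multiple of $k$ in each column. Then there is a template, on $V$ and some auxiliary vertices, such that:*

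- **(T1)** *The palette of $v\in V$ consists of its given colours, and its degree is $m(r+1)-z$. Each auxiliary vertex has degree equal to its palette size, which is 1, 2 or 3.*
- **(T2)** *Each colour lies in $O(\nu\log^2q)$ palettes and lists. The number of palettes containing it is divisible by $k$.*
- **(T3)** *For every admissible $Z$, the edges can be coloured from their lists so that every vertex $x$ sees exactly once each colour $c$ of its palette with $(x,c)\notin Z$.*

*Proof.* A *$\tau$-port* is a place at a vertex for one future edge with list $\tau$. We first create ports and then fill them with edges. The construction does not depend on $Z$. Alongside it we explain how, given $Z$, each port receives a *demand*: the colour its edge must take.

**Step 1: rows.** Consider the digraph on the nodes $(j,i)$ with arcs from $(j,i)$ to $(j,i+1)$ and to $(j-2^i,i+1)$, whenever these nodes exist. This is the standard compaction network. Any nodes $(j_1,0),\dots,(j_z,0)$ with $j_1<\dots<j_z$ are joined to $(1,r),\dots,(z,r)$ by disjoint paths. Indeed, let the $t$-th path visit
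$$\big(t+2^i\lfloor(j_t-t)/2^i\rfloor,\ i\big),\qquad 0\le i\le r.$$
Since $j_t-t$ is non-decreasing in $t$, the first coordinate is strictly increasing in $t$.

For each $v\in V$, identify $(j,i)$ with the colour $c_v(j,i)$. Give $v$ one *row port* for each node other than $(1,r),\dots,(z,r)$. The list of the port for $(j,i)$ consists of that node and its out-neighbours, padded to size three with other nodes $(j,\cdot)$. Each colour lies in the lists of $O(\nu\log q)$ row ports.

Given $Z$, take the paths starting at the $z$ members of $Z$ in row $v$. The port of a node on a path demands the next node of that path. Every other port demands its own node. Thus $v$ demands each colour $c$ of its palette with $(v,c)\notin Z$ exactly once.

**Step 2: a sparse family of triples.** Let $\mathcal T$ initially consist of the lists of the row ports and all triples $\{a,a+2^i,a+2^{i+1}\}\subseteq[q]$.

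For each pair $ab$ contained in the list of a row port, choose $w\in[q]$ uniformly and independently. Walk from $a$ to $w$ in steps whose lengths are the powers of two in the binary expansion of $|w-a|$, smallest first. Do the same from $b$.

After the steps shorter than $2^i$, the walk from $a$ is within $2^i$ of $a$ and is congruent to $w$ modulo $2^i$. So it is then at a given $x$ with probability $O(2^{-i})$, and with probability zero if $|x-a|\ge2^i$. Each colour lies in $O(\nu\log q)$ of the pairs. Hence we can fix the choices so that each $x$ is visited for $O(\nu\log^2q)$ pairs.

The two walks contain a path $a=x_0,x_1,\dots,x_s=b$. Add the triples $\{a,x_h,x_{h+1}\}$, $1\le h<s$, to $\mathcal T$. Each colour now lies in $O(\nu\log^2q)$ triples of $\mathcal T$. For each pair of colours, order the triples containing it and call consecutive ones *linked*. Each triple is linked to at most six others.

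Let $G_\tau$ be the group of vectors in $\mathbb Z_k^{q}$ that are supported on $\tau$ and have coordinate sum zero. A *move* on $(\xi_\tau)\in\bigoplus_{\tau\in\mathcal T}G_\tau$ takes linked triples $\tau,\tau'$ with common pair $ab$, adds a multiple of $\mathbf e_a-\mathbf e_b$ to $\xi_\tau$, and subtracts it from $\xi_{\tau'}$.

*Claim. If $\sum_\tau\xi_\tau=0$ in $\mathbb Z_k^q$, then moves can make every $\xi_\tau$ zero.*

Take the quotient of $\bigoplus G_\tau$ by the subgroup generated by the moves. The class $[a,b]$ of $\mathbf e_a-\mathbf e_b\in G_\tau$ does not depend on $\tau$. These classes generate the quotient, and $[a,b]=[a,c]+[c,b]$ whenever $\{a,b,c\}\in\mathcal T$.

The triples $\{a,x_h,x_{h+1}\}$ express all generators through pairs whose difference is a power of two. The triples $\{a,a+2^i,a+2^{i+1}\}$ express those through the classes $[a,a+1]$. The vectors $\mathbf e_a-\mathbf e_{a+1}$ are linearly independent over $\mathbb Z_k$, so summation is injective on the quotient. This proves the claim.

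**Step 3: clearing residues.** A *padding vertex* is an auxiliary vertex with a palette $\{a\}$ and one port, which demands $a$. For each $\tau\in\mathcal T$, add fewer than $k$ padding vertices to make the number of $\tau$-ports divisible by $k$.

Then, for $a=1,\dots,q-1$ in turn, add $k$ padding vertices whose ports have one common list in $\mathcal T$ containing $a$ and $a+1$. Give each the palette $\{a\}$ or $\{a+1\}$, so that the number of palettes containing $a$ becomes divisible by $k$. The sum of all palette sizes equals the number of ports plus $z|V|$, so divisibility also holds for colour $q$. All later vertices come in groups of $k$ with equal palettes, which preserves it.

Given $Z$, let $\xi_\tau\in G_\tau$ count the demands of the $\tau$-ports modulo $k$. Since $Z$ is admissible, $\sum_\tau\xi_\tau=0$.

For linked $\tau,\tau'$ with common pair $ab$, add $k$ vertices with palette $\{a,b\}$, each with one $\tau$-port and one $\tau'$-port. Each demands $a$ at one of its ports and $b$ at the other. These choices realise any move between $\tau$ and $\tau'$. By the claim, we can arrange that:

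$$\text{for every }\tau,\text{ each colour is demanded by a multiple of }k\text{ of the }\tau\text{-ports}.\tag{2}$$

**Step 4: filling the ports.** Given two $\tau$-ports, at $u_1$ and $u_2$, a *switch* consists of new $(k-1)$-sets $X_1,X_2,X_3$ and new vertices $y_1,y_2,y_3$, all with palette $\tau$. Its edges, all with list $\tau$, are $X_1\cup\{u_1\}$, $X_2\cup\{u_2\}$, and $X_i\cup\{y_j\}$ for $(i,j)\ne(1,1),(2,2)$. It fills the two ports and creates new $\tau$-ports at $y_1$ and $y_2$.

A switch can pass the two demands to $y_1,y_2$ in either order. To see this, record the colour of $X_i\cup\{y_j\}$ in position $(i,j)$ of an array, and that of $X_i\cup\{u_i\}$ in position $(i,i)$. A Latin square of order three passes the demands on unchanged, and its first two diagonal entries can be prescribed arbitrarily. Distinct demands $a,b$ are exchanged by
$$\begin{pmatrix}a&c&b\\c&b&a\\a&b&c\end{pmatrix},\qquad\text{where }\tau=\{a,b,c\}.$$

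While $\tau$-ports remain, take $3k$ of them, or all of them if there are fewer. Pass them through a fixed sequence of $O(k^2)$ switches that can realise every permutation, as in bubble sort. Then fill the first $k$ resulting ports with a single edge with list $\tau$.

By the pigeonhole principle, or by (2) if we took all the ports, some $k$ of the chosen ports have equal demands. We send these demands to the single edge, which preserves (2).

This step uses $O(1)$ vertices and edges per original port, so (T1)–(T3) hold. ∎

## 3. Proof of Theorem 4

Assume $\gamma<1$ and let $\eta$ be sufficiently small. Implicit constants depend only on $k$ and $\gamma$. Note that $\gamma n\le\Delta\le q\le2\Delta\le2n^{k-1}$.

### Step 1: choosing the inputs

By random sampling, fix $B\subseteq H$ with all degrees between $\gamma q/8$ and $\gamma\Delta/2$. Put
$$T=\log^4n,\qquad m=\lfloor q/T\rfloor,\qquad z=k\lfloor q/(kT^{k+1})\rfloor.$$
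Independently for each $v$, choose the distinct colours $c_v(j,i)$ uniformly from $\{c:v\in U_c\}$. Let $I_c$ be the set of $v$ for which $(v,c)$ is an input. Whp the following hold, and we fix such a choice.

- **(I1)** Each colour is given to $O(n/\log^3n)$ vertices.
- **(I2)** Each $k$-set lies in $I_c$ for at least $q/(2T^k)$ colours $c$.
- **(I3)** For all $v$ and $c$, at least $q/T^k$ edges $e\in B$ have $v\in e$ and $e\setminus\{v\}\subseteq I_c$.

Here (I2) follows by applying the hypergeometric tail bound $k$ times. For (I3), (A1) shows that $\Omega(q)$ edges of $B$ at $v$ have their other vertices in $U_c$. The expected count is therefore $\Omega(q/T^{k-1})$. The choice at any one vertex changes the count by $O(q/n)$, so the bounded differences inequality applies.

Take the template from Lemma 5. Each colour lies in $O(n/\log n)$ of its palettes and lists.

### Step 2: embedding the template

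We build a set $Y$ of cells, starting with all cells $(v,c_v(j,i))$. To *claim* a vertex $v$ for a set $C$ of at most three colours is to add $(v,c)$ to $Y$ for each $c\in C$. This is permitted if these pairs are cells outside $Y$ and row $v$ has at most $q/\sqrt{\log n}$ cells of $Y$.

We will put only $O(n/\log n)$ cells into each column of $Y$. So at any time, and for any $C$, all but $3\eta n+o(n)$ vertices may be claimed.

Place the auxiliary vertices on vertices of $V$ one at a time. Each avoids the positions of its template neighbours, and its position is claimed for its palette.

Next replace each template edge, with image $\{s_1,\dots,s_k\}$ and list $\{a,b,c\}$, by the following *gadget*.

1. Choose edges $f_i\ni s_i$ in turn, claiming the vertices of $f_i\setminus\{s_i\}$ for $\{a,b,c\}$.
2. Split these $k(k-1)$ claimed vertices into $k$-sets $S$.
3. For each such $S$ choose two $S$-absorbers. Claim the interior of the first for $\{a,b\}$ and that of the second for $\{a,c\}$.

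All chosen edges are to be distinct and outside $B$. This is possible by (A1) and (A2), because the number of chosen edges at a vertex is at most the size of its row of $Y$, which is $o(q)$.

Give the two matchings of an absorber its two colours, in either order. It then covers the cells claimed for its interior, and it covers $S$ in whichever of the two colours we wish. So the two absorbers can cover $S$ in any two of $a,b,c$. Give every $f_i$ the third colour. The gadget then covers each of its own cells once, and it covers $s_1,\dots,s_k$ in one prescribed colour of the list.

Let $A$ be the union of the gadgets. By Lemma 5:

- $Y$ has $o(q)$ cells in each row and $o(n)$ in each column, and its column sizes are divisible by $k$.
- $d_A(v)$ is the size of row $v$ of $Y$, minus $z$.
- For every admissible $Z$, some colouring of $A$ covers exactly $Y\setminus Z$, each cell once.

### Step 3: an exact fractional colouring

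Let $H'=H\setminus A$. Add $z$ *spare* colours $c$ with $U_c=V$, making $Q=q+z$ colours in all. Call a cell *free* if it is outside $Y$. Row $v$ has exactly $d_{H'}(v)$ free cells.

For $e\in H'$, call $(e,c)$ *allowed* if $(v,c)$ is a free cell for all $v\in e$. Each edge lies in $O(\eta q)$ disallowed pairs. By (A1), for each free cell $(v,c)$, only $O(\eta q)$ pairs $(e,c)$ with $v\in e$ are disallowed.

*Claim. There are weights $w_c(e)=(1\pm O(\eta))/q$ on the allowed pairs such that every edge of $H'$ and every free cell has total weight exactly 1.*

For $\omega\in\mathbb R^{H'}$ put $\partial\omega(v)=\sum_{e\ni v}\omega(e)$. All norms below are maximum norms. We first construct a linear map $L:\mathbb R^V\to\mathbb R^{H'}$ with
$$\partial L\beta=\beta,\qquad\|L\beta\|=O(\|\beta\|/q).\tag{3}$$

For each $k$-set $S$ in turn, use (A2) to choose an $S$-absorber $(M_S^+,M_S^-)$ in $H'$. Exclude from its interior the vertices that have already been interior at least $\gamma^{-2}n^{k-1}$ times. Also exclude the edges already used at least $24\gamma^{-3}n^{k-1}/q$ times.

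At most $\gamma n$ vertices are excluded. Each vertex lies in at most $3\gamma^{-2}n^{k-1}$ absorbers and has degree at most two in each. So the excluded edges have maximum degree at most $\gamma q/4$, and the process never stops. Each edge is used $O(n^{k-1}/q)$ times. Now put
$$b_S=\binom{n-2}{k-1}^{-1}\Big(\sum_{v\in S}\beta(v)-\frac{k-1}{n-1}\sum_{v\in V}\beta(v)\Big),\qquad L\beta=\sum_Sb_S\big(\mathbf 1_{M_S^+}-\mathbf 1_{M_S^-}\big).$$
Since $\sum_{S\ni v}b_S=\beta(v)$ and $b_S=O(n^{1-k}\|\beta\|)$, we have (3).

Let $\mathcal E$ be the space of tuples $(\alpha,\beta_1,\dots,\beta_Q)$ such that $\alpha\in\mathbb R^{H'}$, each $\beta_c\in\mathbb R^V$ is supported on the free cells of column $c$, and $\partial\alpha=\sum_c\beta_c$. A weighting $w$ of the allowed pairs has *load*
$$\Phi w=\Big(\sum_cw_c,\ \partial w_1,\dots,\partial w_Q\Big)\in\mathcal E.$$
The desired all-ones load also belongs to $\mathcal E$.

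Given an element of $\mathcal E$, set
$$w_c=\alpha/Q+L(\beta_c-\partial\alpha/Q).$$
Then $\sum_cw_c=\alpha$ and $\partial w_c=\beta_c$. Let $\Psi(\alpha,\beta)$ be the restriction of $w$ to the allowed pairs. By (3) and the bounds on disallowed pairs, $\|\Psi\|=O(1/q)$ and $\|\Phi\Psi-\mathrm{Id}\|=O(\eta)\le1/2$.

Thus $\Psi(\Phi\Psi)^{-1}$ is a right inverse of $\Phi$ with norm $O(1/q)$. The constant weighting $1/q$ has all loads $1\pm O(\eta)$. Correcting it with this right inverse proves the claim.

### Step 4: the nibble

Form a $(k+1)$-graph $\mathcal H$ whose vertices are the edges of $H'$ and the free cells. For each allowed pair $(e,c)$, include $\{e\}\cup\{(v,c):v\in e\}$ independently with probability $qw_c(e)/2$.

Whp all degrees are $(1\pm n^{-1/3})q/2$. Put $D=(1+n^{-1/3})q/2$. The codegrees are $O(q/n)$, which is at most $D^{1-1/k}$. Apply the Ehard–Glock–Joos theorem with $\delta=1/k$ to the following sets:

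- the hyperedges meeting a given row;
- the hyperedges of a given colour;
- for given $v$ and $c\le q$, the hyperedges from pairs $(e,c')$ with $c'$ spare and $e$ counted in (I3).

Whp their sizes are $\Omega(q^2)$, $\Omega(nq)$ and $\Omega(zq/T^k)$ respectively, all exceeding $D^{1+1/k}$.

The resulting matching is a partial colouring of $H'$. Discard the spare colours and uncolour their edges. For some constant $\epsilon>0$:

- **(N1)** At most $n^{-2\epsilon}q$ free cells in each row, and at most $n^{1-2\epsilon}$ in each column, are uncovered.
- **(N2)** For all $v$ and $c$, there are $\Omega(z/T^k)$ uncoloured edges $e\in H'$ with $v\in e$ and $e\setminus\{v\}\subseteq I_c$.

### Step 5: finishing

Take the uncovered free cells $(v,c)$ one at a time. Give colour $c$ to a still uncoloured edge from (N2) such that, for each of its vertices $u\ne v$, the input $(u,c)$ is uncovered and fewer than $n^{-\epsilon}q$ inputs in row $u$ are covered.

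By (N1), this condition excludes $O(n^{1-\epsilon})$ vertices $u$, and hence $O(n^{-\epsilon}q)$ edges at $v$. Only $O(n^{-\epsilon}q)$ edges at $v$ are coloured during this process. Since $n^{-\epsilon}q=o(z/T^k)$, there is always a choice.

All free cells are now covered. At each vertex, the number of uncoloured edges of $H'$ plus the number of covered inputs is exactly $z$.

Give each remaining edge $e\in H'$ a colour $c$ such that $e\subseteq I_c$ and its $k$ inputs in column $c$ are uncovered. This preserves the last identity. It is possible by (I2), since at most $kz<q/(2T^k)$ colours are excluded.

The set $Z$ of covered inputs has exactly $z$ members in each row. Its column sizes are divisible by $k$, because $|U_c|$, the column sizes of $Y$, and the number of vertices in any matching all are. So $Z$ is admissible. Colouring $A$ to cover $Y\setminus Z$ completes the proof. ∎

## 4. Steiner triple systems and dense regular hypergraphs

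We use the following part of [8, Lemma 3.5], with the definitions of that paper written out.

**Ferber–Kwan.** *There is a constant $\alpha\in(0,1]$ such that whp a random Steiner triple system has a spanning subgraph $G$, with all degrees $(\alpha/2+o(1))n$, satisfying the following. For each $w\ge n/2$, all but at most*
$$\exp\big(-10^{-8}(w/n)^4\alpha^2n\big)\binom nw$$
*of the $w$-sets $W$ are **resilient**. This means that every spanning subgraph of $G[W]$ with minimum degree at least $0.999(w/n)^2\alpha n/2$ contains, for every triple $S\subseteq W$, an $S$-absorber with 18 interior vertices.*

*Proof of Theorem 1.* We show that a system $H$ with this property is $\gamma$-absorbing for a small constant $\gamma\le10^{-5}\alpha$. Condition (A1) is immediate.

Let $S,X,F$ be as in (A2), where we may assume $S\cap X=\emptyset$. Put $w=\lceil(1-10^{-4}\alpha)n\rceil$. The proportion of $w$-sets that contain $S$ and avoid $X$ is at least $\frac12(10^{-5}\alpha)^{\gamma n}$. For small $\gamma$ this exceeds the proportion that are not resilient, so some such $W$ is resilient. Each pair lies in one triple, so $G[W]\setminus F$ has minimum degree at least
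$$(\alpha/2-10^{-4}\alpha-\gamma-o(1))n\ \ge\ 0.999\,\alpha n/2.$$
This gives (A2).

If $n\equiv3\pmod6$, apply Theorem 4 with $q=(n-1)/2$ and every $U_c=V$.

If $n\equiv1\pmod6$, a maximal matching misses some vertex and meets all $(n-1)/2$ triples at that vertex. So it contains a matching $M$ of size $(n-1)/6$. The hypergraph $H\setminus M$ is $\gamma/2$-absorbing. Apply Theorem 4 to it with the sets $V\setminus\{x\}$, for $x\in V(M)$. ∎

*Proof of Theorem 3.* Take $\gamma$ small in terms of $k$ and $\varepsilon$. Then (A1) holds. For (A2) we use the absorbers of [13]. Any two vertices have links in $H\setminus F$ that share at least $\varepsilon\binom{n-1}{k-1}$ sets avoiding $X$.

Given $S=\{s_1,\dots,s_k\}$, choose an edge $\{t_1,\dots,t_k\}$ of $H\setminus F$ avoiding $S\cup X$. Then choose disjoint $(k-1)$-sets $P_i$ of further vertices outside $X$ with $P_i\cup\{s_i\},P_i\cup\{t_i\}\in H\setminus F$. These edges form an $S$-absorber, in which $M^-$ consists of the edges $P_i\cup\{t_i\}$. Apply Theorem 4. ∎

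## 5. Random hypergraphs

We prove Theorem 2. Let $d=p\binom{n-1}{k-1}$, and let $q$ be the right side of (1). Fix
$$\kappa=\frac1{20k^2},\qquad\theta=\frac{\kappa}{4k},\qquad d^*=\max\{n\log n,\ n^{k/2-1+\theta/3}\}.$$
By passing to subsequences, it suffices to treat three ranges separately: $d\ge d^*$; $d\le\min\{d^*,n^2\}$; and $n^2\le d\le d^*$.

### 5.1 The range $d\ge d^*$

**Lemma 6.** *If $d\ge n$, then whp $q-d_H(v)=O(\sqrt d\log n+d/n)$ for all $v$, and one of the following holds.*

1. *$k\mid n$ and $\Delta(H)=\binom{n-1}{k-1}$.*
2. *There are sets $U_1,\dots,U_q$, with sizes $(1-o(1))n$ divisible by $k$, such that each $v$ lies in exactly $d_H(v)$ of them.*

*Proof.* The bound on $a_v=q-d_H(v)$ follows from degree concentration. Write $|H|=\sum_{c\le q}m_c$ with the integers $m_c$ as equal as possible. Put $b_c=n-km_c\ge0$ and $\Sigma=\sum a_v=\sum b_c$. Then $b_c\le\Sigma/q+k=o(n)$.

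Suppose $\max a_v=o(\Sigma)$. Since also $\max a_v=o(q)$, the matrix $(a_vb_c/\Sigma)$ has entries in $[0,1]$. Its row sums are $a_v$ and its column sums are $b_c$. By integrality of flows, some 0–1 matrix has the same sums. Its columns give the sets $V\setminus U_c$.

If $k\nmid n$, then every $b_c\ge1$, so $\Sigma\ge q$ and we are done. Suppose $k\mid n$, so that $q=\Delta(H)$, and put $\sigma^2=d(1-p)$. If $\sigma=O(1)$, the complement of $H$ whp has an isolated vertex, which is case 1.

If $\sigma\to\infty$, any fixed number of standardised degrees are asymptotically independent normal variables. Hence whp $\Delta(H)\ge d+\sigma$, while the average degree is $d+o(\sigma)$. Thus $\Sigma\ge n\sigma/2$, whereas $\max a_v=O(\sigma\log n)$ whp. ∎

In case 1, Baranyai's theorem gives $\chi'(H)\le q$. In case 2, it suffices by Theorem 4 to show that $H$ is whp $\gamma$-absorbing for some constant $\gamma$. Since $d\ge n\log n$, whp all degrees are $(1+o(1))d$ and $\Delta_2(H)=O(d/n)$. This gives (A1). For (A2) we use absorbers of high girth, as in [9].

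Put $g=3k^2/\theta$ and take a $k$-regular bipartite graph of girth greater than $g+k$. Its dual $k$-graph is the union of two edge-disjoint perfect matchings. Deleting one edge $S_0$ leaves an $S_0$-absorber. Let $f_1,\dots,f_k$ be its edges meeting $S_0$. Form $J$ by deleting these edges and the vertices of $S_0$, and contracting each $f_i\setminus S_0$ to one vertex $x_i$.

The $k$-graph $J$ has no Berge cycle of length at most $g$. Its vertices have degree two, except that the $x_i$ have degree $k-1$. Suppose $j\ge1$ of its edges span $v$ vertices. If $j\le g$, then $v\ge(k-1)j+1$. In all cases $2v+k^2\ge kj$. It follows that $v-k\ge(k/2-\theta/3)(j-1)$, and hence
$$n^vp^j\ \ge\ n^kp\ \ge\ nd.\tag{4}$$

Fix a small $\xi>0$. A *frame* assigns $\lceil\xi n\rceil$ ordered $(k-1)$-tuples to each $x_i$, and $\lceil\xi n\rceil$ vertices to each other vertex of $J$, all disjoint. Choosing one assigned object for each vertex of $J$, and undoing the contraction, gives a *copy* of the absorber without $f_1,\dots,f_k$.

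By (4) and Janson's inequality, $H^{(k)}_{n,p/2}$ contains no copy from a given frame with probability at most $e^{-cnd}$, where $c=c(k,\xi)>0$. If some set of at most $2\gamma nd$ edges meets every such copy in $H$, then a random half of $H$ contains no copy with probability at least $2^{-2\gamma nd}$. So such a set exists with probability at most $2^{2\gamma nd}e^{-cnd}$. There are $e^{O(n\log n)}$ frames. Thus, for small $\gamma$, whp no frame has such a set.

Now let $S=\{s_1,\dots,s_k\}$, $X$ and $F$ be as in (A2). The degree and codegree bounds let us greedily choose a frame outside $S\cup X$ in which each tuple assigned to $x_i$ forms an edge of $H\setminus F$ with $s_i$. A copy in $H\setminus F$ extends to an $S$-absorber. This completes the range $d\ge d^*$.

### 5.2 Two tools for the remaining ranges

A *Poisson $k$-graph of intensity $\lambda$* has an independent Poisson$(\lambda)$ number of copies of each $k$-set. On $n$ vertices, we call $\lambda\binom{n-1}{k-1}$ its *degree*.

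**Lemma 7.** *There is $K=K(k)$ such that the following holds for every integer $s\ge1$ and every large multiple $N$ of $k$. With probability at least $1-2^{-s}$, a Poisson $k$-graph on $N$ vertices of intensity at least $Ks^2/N^{k-1}$ has a matching missing at most $2^{-s}N$ vertices.*

*Proof.* This is the fragmentation argument of [10, 18], stopped early. Let $A_0$ be a uniformly random perfect matching of the complete $k$-graph. Then $\mathbb P(I\subseteq A_0)\le\rho^{|I|}$ for all $I$, where $\rho=O(N^{1-k})$.

Let $Q_1,\dots,Q_s$ be independent binomial $k$-graphs of density $64\rho$, and put $\ell_i=\lfloor2^{-i}N/k\rfloor$. Call a $k$-graph *$i$-good* if it has at most $\ell_i$ edges and its union with $Q_1\cup\dots\cup Q_i$ contains a perfect matching.

Given an $(i-1)$-good $A_{i-1}$, let $A_i$ be a smallest subset of it such that $A_i\cup Q_i$ contains an $(i-1)$-good set. Round $i$ *fails* if $|A_i|>\ell_i$. Otherwise $A_i$ is $i$-good.

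Condition on $Q_1,\dots,Q_{i-1}$. For each $Z$ containing an $(i-1)$-good set, fix one such set $h(Z)$. By minimality, $A_i$ is disjoint from $Q_i$ and contained in $h(A_i\cup Q_i)$. So round $i$ is reached and fails with probability at most
$$\sum_Z\ \sum_{I\subseteq h(Z),\,|I|>\ell_i}\mathbb P(Q_i=Z\setminus I)\,\rho^{|I|}\ \le\ 2^{\ell_{i-1}}64^{-\ell_i-1}\ \le\ 4^{-\ell_{i-1}}.$$
It cannot fail if $\ell_{i-1}=0$. The positive $\ell_i$ are distinct, so all rounds succeed with probability at least $2/3$. In that case $\bigcup Q_i$ contains the required matching. For large $K$, the Poisson $k$-graph contains $s$ independent trials of this experiment. ∎

Adding a private vertex to each edge, the Molloy–Reed theorem gives the following for multihypergraphs.

**(MR)** *If $D\to\infty$, $\Delta(R)\le D$ and $\Delta_2(R)=O(D^{1-1/(2k)})$, then $R$ has list chromatic index at most $D+D^{1-4\kappa}$.*

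**Lemma 8.** *Let $D\le n^{k-1}$, $D^{1-\kappa}\ge\log n$ and $\varepsilon=D^{-3\theta}$. Let $R$ be a $k$-uniform multihypergraph on $V$ with $\Delta_2(R)\le D^{1-1/(2k)}$, whose degrees are $(1+o(1))D$ and differ by at most $D^{1-\kappa}$. Take $\Delta(R)+\lceil2kD^{1-\kappa}\rceil$ colours, with sets $U_c$ of size $(1-o(1))n$ such that each vertex is outside at most $D^{1-\kappa}$ of them.*

*Then $R$ has a proper partial colouring, with class $c$ inside $U_c$, such that the sets $W_c\subseteq U_c$ of vertices not covered by colour $c$, and the uncoloured part $R'$, satisfy:*

- *$|W_c|\ge\varepsilon n/2$ for every $c$.*
- *Each vertex lies in $O(\varepsilon D)$ sets $W_c$, and each $k$-set lies in at most $2\varepsilon^kD$.*
- *$\Delta(R')\le2\varepsilon D$ and $\Delta_2(R')\le2\varepsilon\Delta_2(R)+O(\log n)$.*

*Proof.* By (MR), colour all of $R$ from the lists $\{c:e\subseteq U_c\}$. Each vertex misses $O(D^{1-\kappa})$ colours. Now uncolour each edge independently with probability $\varepsilon$.

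Fix a $k$-set. For all but $O(D^{1-\kappa})$ colours $c$, its vertices lay in $k$ different edges of colour $c$. For these colours it lies in $W_c$ independently with probability $\varepsilon^k$. Since $\varepsilon^kD=D^{1-3\kappa/4}\gg D^{1-\kappa}\ge\log n$, Chernoff bounds give all the assertions. ∎

We will cover the sets $W_c$ using a Poisson $k$-graph of degree $D^{1-\theta}$. Its intensity $\lambda$ satisfies
$$\frac{\lambda}{2\varepsilon^kD}\Big(\frac{\varepsilon n}2\Big)^{k-1}=\Omega(D^{2\theta}).\tag{5}$$
From now on, put $D_0=d$ and $D_{i+1}=D_i^{1-\theta}$.

### 5.3 The range $d\le\min\{d^*,n^2\}$

We show that whp $\chi'(H)=\Delta$, where $\Delta=\Delta(H)$. As in [4], we remove matchings in several rounds until the nibble error is smaller than the fluctuations of the degrees.

If $d\to0$, then whp $H$ has no Berge cycle, and greedy colouring outwards from a root uses $\Delta$ colours. So assume $d=\Omega(1)$. Define $u>0$ by
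$$(d+u)\log(1+u/d)-u=\tfrac23\log n.$$
Then $u\ge\sqrt{d\log n}$, and $u=\Theta(\sqrt{d\log n})$ if $d\ge\log n$. Replacing $u$ by $1.1u$ multiplies the left side by at most $1.21$. Standard binomial tail estimates and the second moment method therefore give
$$\mathbb P\big(d_H(v)\ge d+u-O(1)\big)\le n^{-2/3+o(1)},\qquad \Delta\ge d+1.1u\ \text{ whp}.\tag{6}$$

Let $t=O(1)$ be the first index with $D_t\le u^{1+2\kappa}$. If $t=0$, put $R=H$ and $q_0=0$, and go to Case 1 below. Otherwise $u\ge\log n$ and $D_t\ge u^{1+\kappa}$.

**Exposure.** Let $H^*=G_0+\dots+G_t$ be a sum of independent parts. For $i\ge1$, $G_i$ is Poisson of degree $D_i$. The part $G_0$ is binomial, with density chosen so that the simple $k$-graph underlying $H^*$ is $H$.

Given $H$, the numbers of surplus copies of its edges are dominated by independent Poisson variables of mean $O(d^{1-\theta}/n^{k-1})=o(1/d)$. So whp a chosen maximum-degree vertex $x$ of $H$ lies in no surplus copy, and every vertex lies in at most $\log n$. If $d\le n^{1/100}$, then whp $H^*=H$.

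Let $V_0$ consist of the $\lfloor n/2\rfloor$ vertices of lowest degree in $G_0$. By Chebyshev's and Markov's inequalities for $G_0$, and Chernoff bounds for the other parts, whp they all have degree at most $d+o(u)$ in $H^*$.

Define $U_1,U_2,\dots$ by omitting $n\bmod k$ vertices of $V_0$ each time, in cyclic order. Among $O(D)$ consecutive sets, a vertex is omitted $O(D/n+1)$ times. For $D\le d\le n^2$ this is $o(u)$, and for $D=D_i$ it is at most $D^{1-\kappa}$.

**Rounds.** For $i=0,\dots,t-1$, let $R_i$ be the uncoloured part of $G_0+\dots+G_i$. Apply Lemma 8 to it, with $D=D_i$ and the next unused colours.

The part $G_{i+1}$ is independent of the resulting sets $W_c$. By Poisson splitting, it contains edge-disjoint independent Poisson $k$-graphs on these sets, each with a $1/(2\varepsilon^kD)$ share of its intensity. In the one on $W_c$, give colour $c$ to a uniformly random maximum matching.

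Use (5) and Lemma 7 with $s=\lceil D^{\theta/2}\rceil$. By symmetry, each vertex of $W_c$ stays uncovered with probability at most $2^{1-s}$, independently for different $c$. So whp this happens $o(\log n)$ times at each vertex, and never if $d>n^{1/100}$.

The hypotheses of Lemma 8 hold whp in every round, by induction:

- The degrees of $R_{i+1}$ are $d_{G_{i+1}}(v)\pm O(\varepsilon D)=(1+o(1))D_{i+1}$.
- They differ by $O(u)$, because the degrees of $G_0+\dots+G_{i+1}$ do, and every vertex misses $o(u)$ colours. This is below $D_{i+1}^{1-\kappa}$ when $i+1<t$.
- The codegrees are $O(1)$ if $d\le n^{1/100}$, and $O(D_{i+1}/n+\log n)$ otherwise.

After $t$ rounds, let $q_0$ be the number of colours used and let $R$ be the uncoloured part. Then
$$d_R(v)=d_{H^*}(v)-q_0+o(u).\tag{7}$$
If $d>n^{1/100}$, the error term vanishes for $v\notin V_0$. In both cases below we apply (MR) with $D=\Theta(D_t+u)$, so its error is $O(u^{1-2\kappa})$.

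**Case 1: $d\le n^{1/100}$.** Let $X=\{v:d_H(v)\ge d+u\}$. Let $E_1$ be the set of edges meeting $X$, and let $E_2$ be the set of other edges meeting an edge of $E_1$. By (6), (7) and (MR), we can colour $H\setminus E_1$ with $d+u+o(u)\le\Delta-1$ colours.

By (6), the expected number of paths with at most four edges joining two vertices of $X$ is at most $d^4n^{1-4/3+o(1)}=o(1)$. The expected number of connected subgraphs with at most four edges that contain both a cycle and a vertex of $X$ is at most $d^4n^{-2/3+o(1)}=o(1)$. So whp $E_1\cup E_2$ has no cycle, and each of its components contains exactly one vertex of $X$.

Give the edges at each vertex of $X$ distinct colours from $[\Delta]$. Each edge of $E_2$ meets exactly one edge of $E_1$. If the two have the same colour, recolour the $E_2$-edge with colour $\Delta$.

Two intersecting edges of $E_2$ meet the same edge of $E_1$ and had different colours, so they are not both recoloured. The resulting colouring is proper.

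**Case 2: $d>n^{1/100}$.** By [4, Appendix C], for $n^{1-k}\log^4n\le p\le0.99$ the two largest degrees of $H$ whp differ by at least $\sqrt{pn^{k-1}}/\log^2n$. Here this exceeds $2u^{1-\kappa}$.

By (6), $x\notin V_0$. So (7) gives $d_R(x)=\Delta-q_0$. Every other vertex has degree at most $\Delta-q_0-u^{1-\kappa}$ in $R$. This follows from the gap for vertices outside $V_0$, and from (6) for vertices in $V_0$.

Give the edges of $R$ at $x$ distinct colours from a set of $\Delta-q_0$ new colours. Every other edge loses at most $k\Delta_2(R)=o(u^{1-\kappa})$ of these colours. Hence (MR) completes the colouring.

### 5.4 The range $n^2\le d\le d^*$

This range occurs only for $k\ge6$. Here small absorbers need not exist, so we embed the template using large gadgets. The next lemma uses many independent copies to afford a union bound over vertex sets, a device also used in [14].

**Lemma 9.** *Let $N\ge n$ be an integer and let $w\ge\sqrt n$. Whp a Poisson $k$-graph $G$ on $V$ of intensity at least $N\log^5n/w^{k-1}$ has the following property. Take any list of at most $n^k$ sets $W_i$, with sizes at least $w$ and divisible by $k$, such that no $k$-set lies in more than $N$ of them. Then $G$ contains edge-disjoint perfect matchings of all the $W_i$.*

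*Proof.* Put $\ell=\lceil\log^2n\rceil$ and $M=N\ell$. Split $G$ randomly into $M$ parts, which are independent Poisson $k$-graphs. Fix a set $W$ of permitted size.

By Lemma 7, each part lacks a perfect matching of $W$ with probability at most $n^{-2}$. So the probability that at least $M/4$ parts lack one is $o(2^{-n})$. On the other hand, suppose that, conditional on $G$, a part lacks one with probability above $1/2$. Then at least $M/4$ parts lack one with conditional probability at least $1/3$.

By a union bound, whp $G$ is such that for every $W$, a random subgraph of density $1/M$ has a perfect matching of $W$ with probability at least $1/2$. At density $1/N$ the failure probability is then at most $2^{-\ell}$. Assign each edge to at most one of the sets $W_i$ containing it, to each with probability $1/N$. A union bound finishes the proof. ∎

**Setup.** Put $\zeta=1/(10k)$ and $q_1=\lfloor n^{2-\zeta}\rfloor$, and let $w_0\sim n^{1-6\zeta}$ be a multiple of $k$. Let $t$ be the first index with $D_t\le n^{1+\zeta}$.

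Generate $H$ from a binomial part $G_0$ and the following independent Poisson parts. Each satisfies the hypothesis of Lemma 9 with the stated parameters, rounding $N$ up.

| Part | Degree | $N$ | $w$ |
|---|---|---|---|
| $G_{i+1}$, $0\le i<t$ | $D_{i+1}$ | $2D_i^{1-3k\theta}$ | $D_i^{-3\theta}n/2$ |
| $G'$ | $n^{2-\zeta/2}$ | $n^{2+4\zeta}(w_0/n)^k\sim n^{1.4+4\zeta}$ | $w_0$ |
| $G''$ | $n^{2-\zeta/2}$ | $q_1$ | $n/2$ |
| $P$ | $n^{1+2\zeta}$ | $2n^{1+3\zeta/2}$ | $n/2$ |

The expected number of surplus copies is $O(d^2n^{2-k-\theta})=o(1)$, so whp the parts partition $H$. Fix an outcome in which this holds, Lemma 9 holds for each Poisson part, and case 2 of Lemma 6 holds. We may also assume that each part of expected degree $D$ has degrees $D\pm\sqrt D\log n$ and codegrees $O(D/n+\log n)$.

Each vertex is outside at most $qn^{-2/3}$ of the sets $U_c$. After a random reordering of the colours, each vertex is outside at most an $n^{-1/2}$ proportion of the sets in any interval of at least $n$ colours.

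**The absorber.** Let $m=\lceil2n^{1+2\zeta}\rceil$, and let $z=n^{1+2\zeta}-n^{1+3\zeta/2}+O(1)$ be a multiple of $k$.

Greedily assign to each $e\in P$ a colour $c(e)\le q_1$ with $e\subseteq U_{c(e)}$, so that intersecting edges get different colours. Then greedily choose the colours $c_v(j,i)\le q_1$ of Lemma 5, so that they give cells and $(v,c(e))$ is an input whenever $v\in e\in P$.

We can ensure that no colour is given to more than $n^{4\zeta}$ vertices. Indeed, there are $n^{1+2\zeta+o(1)}$ assignments per row, so only $o(q_1)$ colours are excluded at any step.

Apply Lemma 5 with the colour set $[q_1]$. Each colour lies in at most $n^{4\zeta+o(1)}$ palettes and lists, so the template has at most $n^{2+3\zeta+o(1)}$ vertices and edges. Place its auxiliary vertices as in Section 3, Step 2, keeping at most $n^{1+4\zeta}$ claimed cells in each row. After that, drop the restriction on rows.

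For each template edge in turn, with image $S$ and list $\tau$, choose a uniformly random $w_0$-set $W$ of vertices outside $S$ that can be claimed for $\tau$, and claim it. Each column receives only $o(n)$ claimed cells, so at least $n/2$ vertices are always available.

The gadget consists of one perfect matching of $W\cup S$ and two of $W$. Colouring these matchings with the three colours of $\tau$ simulates the template edge in any colour of its list.

A fixed $k$-set meets $O(n^{1+4\zeta})$ images $S$. For every other template edge, it lies in $W$ with conditional probability at most $(2w_0/n)^k$. So whp these sets satisfy the condition of Lemma 9 for $G'$, which supplies all the gadgets.

Next use $G''$ to cover the unclaimed cells of each column $c\le q_1$ by a matching of colour $c$. Their number is divisible by $k$, by (T2).

**The other colours.** Let $R_0$ consist of the edges outside $G_1,\dots,G_t,P$ that are in neither the gadgets nor these matchings.

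In round $i=0,\dots,t-1$, apply Lemma 8 to $R_i$ with $D=D_i$ and the next unused colours. Complete every colour class exactly, using Lemma 9 for $G_{i+1}$. Let $R_{i+1}$ be the uncoloured part of $R_i\cup G_{i+1}$.

Let $C_i$ be the interval of colours above $q_1$ that are unused after $i$ rounds. By (T1),
$$d_{R_i}(v)+\sum_{j>i}d_{G_j}(v)+d_P(v)-z=|\{c\in C_i:v\in U_c\}|.\tag{8}$$

We check that each round is possible. As in Section 5.3, $R_i$ has degrees $(1+o(1))D_i$ and codegrees $O(D_i/n+\log n)$. For $i<t$, (8) gives
$$\Delta(R_i)+D_{i+1}/2\ \le\ |C_i|\ \le\ n^\zeta D_i,$$
so enough colours remain. It also shows that the degrees of $R_i$ differ by at most $n^{-1/3}D_i\le D_i^{1-\kappa}$. Our ordering of the colours gives the required condition on the sets $U_c$.

After the last round, $\Delta(R_t)\le2n^{1+\zeta}$ and $|C_t|=(1+o(1))n^{1+3\zeta/2}$. Greedily colour all of $R_t$ with colours from $C_t$, so that class $c$ is a matching inside $U_c$ covering at most $n/3$ vertices. Complete these classes exactly, using Lemma 9 for $P$.

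By (8), the uncoloured part of $P$ is now $z$-regular. Give each of its edges $e$ the colour $c(e)$. These edges cover an admissible set $Z$ of inputs. By (T3), the gadgets can be coloured to cover exactly the other claimed cells.

Every edge is now coloured and every cell is covered once. Hence $\chi'(H)\le q$, which completes the proof of Theorem 2. ∎
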